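# A character formula for Cherednik algebras in large characteristic

Claude

*Autonomous unpublished manuscript*

## Contents

Introduction

1. The matrices $\mathsf D^\nu$.
2. Change of parameter.
3. A second grading.
4. Double affine Hecke algebras and local systems.
5. A periodic arrangement.
6. Positivity.
7. Proofs.

## Introduction

### 0.1

Let $W$ be the Weyl group of an irreducible reduced root system of rank $r$, with coroot lattice $\Lambda$. Let $\mathbf k$ be an algebraically closed field of characteristic $p\nmid|W|$ and let $V=\mathbf k\otimes\Lambda$. For $c\in\mathbf k$, the rational Cherednik algebra $H_c$ is the quotient of $T(V\oplus V^*)\rtimes W$ by the relations
$$[x,x']=[y,y']=0,\qquad [y,x]=\langle y,x\rangle-c\sum_s\langle y,\alpha_s\rangle\langle\check\alpha_s,x\rangle s.$$
Here $x,x'\in V^*$, $y,y'\in V$, and $s$ runs over the reflections. Both $H_c$ and its trigonometric version are degenerations of the double affine Hecke algebra.

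In characteristic $0$, away from roots of unity, simple modules of these algebras are governed by perverse sheaves on $\mathbf Z/m$-graded Lie algebras, see [Va], [LY1]. Lusztig and Yun [LY2] described the resulting polynomials by means of a hyperplane arrangement and a bar operator. That theory requires the stabilizer of a weight in the affine Weyl group to be finite. In characteristic $p$, and at roots of unity, the stabilizer is infinite and the arrangement becomes periodic. This is the case studied here.

In characteristic $p$, the irreducible characters of $H_c$ were found by Latour [La] in rank one and by Balagović and Barnes [BB] for $S_3$. Particular modules for other groups were treated in [BC], [DS], [CK]. In type $A$, Bezrukavnikov, Finkelberg and Ginzburg [BFG] related $H_c$ to the Hilbert scheme. When a symplectic resolution is available, the simple modules are expected to form a canonical basis, see [Ok], [Lo2], [Hi]. The model for this is Lusztig's conjecture on modular representations of Lie algebras, proved in [BM]. In types $D,E,F,G$ there is no symplectic resolution, and we know of no published character formula for general $W$.

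### 0.2

Let $\hat W$ be the set of irreducible representations of $W$. Let $\kappa_E\in\mathbf Z$ be the scalar by which the sum of the reflections acts on $E\in\hat W$, and set $d_{EF}=\kappa_F-\kappa_E$.

Let $\Delta_c(E)=S(V^*)\otimes E$ be the Verma module, graded by polynomial degree. Let $L_c(E)$ be its unique graded simple quotient, which is finite dimensional. For a graded $W$-module $M$ we set $\operatorname{ch}M=\sum_n[M_n]u^n$.

Each element of $\mathbf F_p$ is represented by a unique *even* integer $c$ with $0\le c<2p$. We use this representative and set $\nu=c/p$. In §1 we define polynomials $\mathsf D^\nu_{E,F,j}\in\mathbf Z[v]$ for $E,F\in\hat W$, $j\in\mathbf Z$.

**Theorem 0.3.** *There exists $p_0$, depending only on $W$, such that for all $p>p_0$, all $c$ as above and all $E\in\hat W$,*
$$\operatorname{ch}\Delta_c(E)=\sum_{F\in\hat W,\ j\in\mathbf Z}\mathsf D^\nu_{E,F,j}(1)\,u^{pj-cd_{EF}}\operatorname{ch}L_c(F).$$

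### 0.4

The matrix $\mathsf D^\nu$ is computed from the character table of $W$ and the number $\nu$, by the same recursion in all types. It changes only when $\nu$ crosses a fraction $j/d_{EF}$. It is unitriangular, so the theorem determines every $\operatorname{ch}L_c(E)$.

The variable $v$ has the following meaning. Let $\hat H_c$ be the completion of $H_c$ at the central character of the modules $L_c(E)$, see 2.1.

**Theorem 0.5.** *Let $p>p_0$. Then $\hat H_c$ is Morita equivalent to the completion of a Koszul algebra. The coefficient of $v^l$ in $\mathsf D^\nu_{E,F,j}$ is the multiplicity of $L_c(F)$, with lowest degree $pj-cd_{EF}$, in the $l$-th radical layer of $\Delta_c(E)$. In particular $\mathsf D^\nu_{E,F,j}\in\mathbf N[v]$.*

The proof passes through the double affine Hecke algebra $\mathbb H$ over $\mathbf C$ with $q=e^{2\pi i/p}$ and $t=q^{-c}$. It also gives an analogue of the theorem of Andersen, Jantzen and Soergel [AJS] on quantum groups. Integral weights and characters are defined in 5.1.

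**Theorem 0.6.** *Let $c\neq0$.*

(a) *The category of iterated extensions of any finite set of finite dimensional simple $\mathbb H$-modules is equivalent to the category of finite dimensional nilpotent modules over a quadratic algebra.*

(b) *For $p>p_0$, the simple modules with integral weights over $\mathbb H$, and those over the trigonometric Cherednik algebra in characteristic $p$, have the same set of characters. In particular, each $\dim L_c(E)$ is the dimension of a simple $\mathbb H$-module.*

### 0.7

In §§2, 3 we use Losev's wall-crossing functors [Lo1] to transport a second grading from $\hat H_0$ to $\hat H_c$. We then compute the graded Euler form on Verma modules. The main difficulty is to show that this grading is positive.

In §4 we identify $\mathbb H$-modules with local systems on a smooth projective variety. Simpson's formality theorem then provides a contracting automorphism of each completed block. In §5 we carry this automorphism to characteristic $p$, using a periodic version of the arrangement in [LY2, 1.2]. In §6 we show that its existence forces positivity.

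Several ingredients have antecedents. The factorization in 1.2 is modelled on the wall factorization of $K$-theoretic stable bases [OS]. Presentations by alcoves like that of 5.2 occur in the work of Liu [Li] and Webster [We]. The passage from positivity to Koszulity in 6.4 is Kaledin's argument, see [BM]. A different use of Hodge-theoretic ideas for Cherednik algebras, in characteristic $0$, is due to Griffeth [Gr].

We treat only equal parameters $c\in\mathbf F_p$, and we obtain no explicit value for $p_0$.

### 0.8. Notation

"Large" always means larger than a bound depending only on $W$. The theorems are unaffected by extension of $\mathbf k$, so we take $\mathbf k$ to be an algebraic closure of $\mathbf F_p(\xi)$, with $\xi$ transcendental. We write $\mathbf Y=\mathbf R\otimes\Lambda$ and $\Lambda^*=\operatorname{Hom}(\Lambda,\mathbf Z)$. The radical of a semilocal algebra is denoted by $J$.

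## 1. The matrices $\mathsf D^\nu$

### 1.1

Let $\nu\geq0$ be a rational number such that no $\nu d_{EF}$ is a positive integer. This holds for $\nu=c/p$ when $p$ is large.

We consider matrices $\mathsf M$ indexed by $\hat W\times\hat W$ with entries
$$\mathsf M_{EF}=\sum_j\mathsf M_{E,F,j}z^j\in\mathbf Z[v,v^{-1}]((z)).$$
Let $\overline{\mathsf M}$ be obtained from $\mathsf M$ by $v\mapsto v^{-1}$. Let $\mathsf M^\dagger$ be obtained by transposing and substituting $v\mapsto v^{-1}$, $z\mapsto z^{-1}$, when this makes sense.

Let $\mathcal U_\nu$ be the set of matrices $1+\mathsf M$ such that $\mathsf M_{E,F,j}=0$ unless $j>\nu d_{EF}$. Let $\mathcal U'_\nu$ be the set of matrices $1+\mathsf M$ such that $\mathsf M_{E,F,j}=0$ unless $0<j<\nu d_{EF}$. Both are groups, and

(a) $\mathcal U_\nu\cap\mathcal U'_\nu=\{1\}$, $\quad(\mathcal U'_\nu)^\dagger\subset\mathcal U_\nu$.

### 1.2

Define $\mathsf G$ by
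$$\mathsf G_{EF}=\frac1{|W|}\sum_{w\in W}\operatorname{tr}(w,E)\operatorname{tr}(w,F)\,\frac{\det(1-zv^{-1}w,\mathbf Y)}{\det(1-zvw,\mathbf Y)}.$$

(a) *There is a unique $\mathsf S=\mathsf S^\nu\in\mathcal U'_\nu$ such that $\mathsf{SG}\in\mathcal U_\nu$.*

Write $\mathsf G=\sum_{j\geq0}\mathsf G_jz^j$ and $\mathsf S=\sum_{j\geq0}\mathsf S_jz^j$, so that $\mathsf G_0=\mathsf S_0=1$. The condition says that
$$\mathsf S_{E,F,j}=-\sum_{i<j}(\mathsf S_i\mathsf G_{j-i})_{EF}\qquad\text{for }0<j<\nu d_{EF}.$$
This determines $\mathsf S$ in finitely many steps.

### 1.3

Let $\mathsf R^0=\mathsf{SGS}^\dagger\in\mathcal U_\nu$. For $\nu=c/p$ with $p$ large, the following hold.

(a) *There is a function $s:\hat W\to\mathbf Z$ such that the matrix $\mathsf R_{EF}=v^{s(E)-s(F)}\mathsf R^0_{EF}$ satisfies $\mathsf R\overline{\mathsf R}=1$. The matrix $\mathsf R$ does not depend on the choice of $s$.*

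(b) *There is a unique $\mathsf D=\mathsf D^\nu\in\mathcal U_\nu$ such that $\mathsf D=\mathsf R\overline{\mathsf D}$ and all coefficients of $\mathsf D-1$ lie in $v\mathbf Z[v]$.*

Existence is proved in 7.1. We check uniqueness here. The condition in (a) reads
$$v^{2s(E)-2s(F)}\mathsf R^0_{EF}=\big((\overline{\mathsf R^0})^{-1}\big)_{EF}.$$
It determines $s(E)-s(F)$ whenever $\mathsf R^0_{EF}\ne0$, hence it determines $\mathsf R$.

The equation in (b) expresses $\mathsf D_{E,F,j}-\overline{\mathsf D}_{E,F,j}$ in terms of coefficients with a smaller value of $j-\nu d_{EF}$. This determines $\mathsf D$ recursively.

### 1.4. Example

Let $W=\{\pm1\}$, order $\hat W$ as (trivial, sign), and let $1/2<\nu<3/2$. With $a=v-v^{-1}$ we find
$$\mathsf S=\begin{pmatrix}1&0\\-az&1\end{pmatrix},\qquad
\mathsf R=\frac1{1-v^2z^2}\begin{pmatrix}1-z^2&az^{-1}\\az^3&1-z^2\end{pmatrix},\qquad
\mathsf D^{-1}=\begin{pmatrix}1&-vz^{-1}\\-vz^3&1\end{pmatrix}.$$
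Thus the two simple modules have dimensions $2c-p$ and $3p-2c$.

## 2. Change of parameter

### 2.1

The $p$-th powers of the elements of $S(V^*)^W$ and $S(V)^W$ generate a central polynomial subalgebra $Z_0$ of $H_c$. The algebra $H_c$ is free of finite rank over $Z_0$. Let $\hat H_c$ be its completion at the origin of $Z_0$. The simple $\hat H_c$-modules are the $L_c(E)$.

We grade $H_c$ by $\deg V^*=1$, $\deg V=-1$. By a graded module over a completed algebra we mean a finitely generated module with compatible gradings on its quotients by the powers of the central maximal ideal. A graded module and its completion are denoted by the same symbol.

Let $\Delta_c(E,j)$ and $L_c(E,j)$ be $\Delta_c(E)$ and $L_c(E)$, regraded to have lowest degree $pj-c\kappa_E$. The Euler element $\sum_i x_iy_i-c\sum_ss$ acts on the degree $n$ part of $\Delta_c(E,j)$ by $n$. Hence all graded composition factors of $\Delta_c(E,j)$ have the form $L_c(F,j')$.

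The anti-automorphism exchanging $V$ with $V^*$ and inverting $W$ defines a duality on graded modules with finite dimensional components. It fixes each $L_c(E,j)$. Let $\nabla_c(E,j)$ be the dual of $\Delta_c(E,j)$; it is cofree over $S(V)$. The Koszul resolution gives the following facts in the graded category.

(a) *$\operatorname{Ext}^\bullet(\Delta_c(F,j),M)$ is computed by a complex with terms $\operatorname{Hom}_W(F\otimes\bigwedge^iV,M_{n-i})$, where $n=pj-c\kappa_F$.*

(b) *$\operatorname{Ext}^\bullet(\Delta_c(F,j),\Delta_c(E,0))$ is $\mathbf k$ if $(F,j)=(E,0)$. Otherwise it vanishes unless $j>\nu d_{EF}$.*

(c) *$\operatorname{Ext}^\bullet(\Delta_c(F,j),\nabla_c(E,0))$ is $\mathbf k$ if $(F,j)=(E,0)$, and is $0$ otherwise.*

### 2.2

Until the end of 2.4 we work over $\mathbf C$, and we allow a parameter $c$ to be any conjugation invariant function on the reflections. Let $\mathcal O_c$ be the category $\mathcal O$ of [GGOR], with its functor $KZ$. It is ordered by declaring $E>F$ when the scalars of $\sum_sc(s)s$ on $E$ and on $F$ differ by a positive rational number.

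A bimodule is *Harish-Chandra* (HC) if it is finitely generated and the adjoint actions of $S(V)^W$ and $S(V^*)^W$ are locally nilpotent. A parameter is *spherical* if the trivial idempotent of $W$ generates the unit ideal. This holds on a dense Zariski open set.

We use the following results. In each of them $c-c'$ takes values in $2\mathbf Z$, which makes the KZ twist trivial.

(a) ([Lo1, §3], [BeC].) *Tor and Ext of HC bimodules are HC. Tor and Ext of an HC bimodule with an object of $\mathcal O$ lie in $\mathcal O$. Derived tensor product with a projective generator of $\mathcal O$ is exact and faithful on HC bimodules. The functor $D^b(\mathcal O_c)\to D^b(H_c\text{-mod})$ is fully faithful. There is an HC $(H_c,H_{c'})$-bimodule $\mathcal B_0$, a product of shift bimodules, such that $\mathcal B_0\otimes-$ commutes with $KZ$.*

(b) ([Ro, §5], [Lo1, §4.2].) *If one of the orders defined by $c,c'$ refines the other, there is an equivalence $\mathcal O_{c'}\to\mathcal O_c$ which commutes with $KZ$ and takes $\Delta_{c'}(E)$ to $\Delta_c(E)$.*

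(c) ([Lo1, Theorem 4.1].) *If $c,c'$ are spherical and lie in opposite open chambers for these orders, there is an HC bimodule $\mathcal B$ such that $\mathcal B\otimes^L-$ is an equivalence $D^b(\mathcal O_{c'})\to D^b(\mathcal O_c)$ taking $\Delta_{c'}(E)$ to $\nabla_c(E)$.*

### 2.3

We show:

(a) *The equivalence $\Phi$ of 2.2(b) is derived tensor product with an HC bimodule.*

The algebra $H_c$ is prime, and by 2.2(a) it has finite length as a bimodule. Hence it has a smallest nonzero ideal $I$, and $I^2=I$. Inverting the discriminant makes $H_c$ simple. Therefore a module in $\mathcal O_c$ is killed by $KZ$ exactly when it is killed by $I$. It follows that $\operatorname{Hom}_{H_c}(I\otimes_{H_c}I,-)$ is the composition of $KZ$ with its right adjoint.

Set $\mathcal B=\operatorname{Hom}_{H_c}(I\otimes_{H_c}I,\mathcal B_0)$. For a projective $P\in\mathcal O_{c'}$ we have functorial isomorphisms
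$$\mathcal B\otimes^LP=\operatorname{Hom}(I\otimes I,\mathcal B_0\otimes P)=\operatorname{Hom}(I\otimes I,\Phi P)=\Phi P.$$
The first follows from 2.2(a). The second holds because $\mathcal B_0\otimes P$ and $\Phi P$ have the same image under $KZ$. The third is the full faithfulness of $KZ$ on projectives [GGOR, 5.16]. This proves (a).

### 2.4

We show:

(a) *For every constant parameter $c\in\mathbf C$ there is an HC $(H_c,H_{c+2})$-bimodule $\mathcal B$ inducing an equivalence $D^b(H_{c+2}\text{-mod})\to D^b(H_c\text{-mod})$. It takes $\Delta_{c+2}(E)$ to $\nabla_c(E)$ if $c\in\mathbf Q\cap(-2,0)$, and to $\Delta_c(E)$ otherwise.*

We first obtain such an equivalence on $D^b(\mathcal O)$. If $c\notin\mathbf Q\cap(-2,0)$, we apply 2.3(a).

Otherwise choose a large generic $2\mathbf Z$-valued parameter $\eta$ whose direction is close to that of the constant parameter $1$. Then $c+2+\eta$ and $c-\eta$ are spherical and lie in opposite open chambers. Their orders refine those of $c+2$ and $c$ respectively. We compose 2.2(c) with two equivalences from 2.3(a).

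For each bimodule $\mathcal B$ just used, the cones of the unit and counit of the adjunction $(\mathcal B\otimes^L-,R\operatorname{Hom}(\mathcal B,-))$ have HC cohomology. They are killed by tensoring with a projective generator of $\mathcal O$, so they vanish by 2.2(a). Thus each $\mathcal B$ gives an equivalence on all modules, and those of 2.3(a) are Morita equivalences. This proves (a).

The generalized eigenspaces of the adjoint action of the Euler element give $\mathcal B$ a $\mathbf Z$-grading.

### 2.5

We return to characteristic $p$ and show:

(a) *Let $p$ be large and $c\in\mathbf Z$. There is a graded $Z_0$-central $(H_c,H_{c+2})$-bimodule $\mathcal B$ inducing a derived equivalence, such that the objects $N_E=\mathcal B\otimes^L\Delta_{c+2}(E,0)$ satisfy one of the following.*

(i) *$N_E\cong\Delta_c(E,0)$ for all $E$.*

(ii) *There is $\tau$, with $c/p<\tau<(c+2)/p$, having the following property for all $E$. Let $\mathcal T_E$ be the triangulated category generated by the $\Delta_c(F,j)$ with $j=\tau d_{EF}>0$. Then $\operatorname{Hom}^\bullet(\mathcal T_E,N_E)=0$, and there is a morphism $\Delta_c(E,0)\to N_E$ with cone in $\mathcal T_E$.*

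First let $c_0\in\mathbf Q\cap(-2,0)$, in characteristic $0$. The cone of $\Delta_{c_0}(E)\to\nabla_{c_0}(E)$ is built by finitely many triangles from the $\Delta_{c_0}(F)$ with $-c_0d_{EF}\in\mathbf Z_{>0}$. Each such $\Delta_{c_0}(F)$ is placed in relative degree $-c_0d_{EF}$, and has no Ext with $\nabla_{c_0}(E)$.

For any $c_0\in\mathbf C$, consider the bimodule of 2.4(a), finite projective resolutions, the adjunction isomorphisms and these triangles. They are defined over a finitely generated subring of $\mathbf C$. By generic freeness, after inverting one element of this ring they survive every specialization. We apply this first to a transcendental $c_0$, and then to the finitely many algebraic values left uncovered. This covers every $c\in\mathbf F_p$ for $p$ large.

If $c\equiv c_0\pmod p$ with $c_0\in\mathbf Q\cap(-2,0)$, the equation $pj-cd_{EF}=-c_0d_{EF}$ becomes $j=\tau d_{EF}$, where $\tau=(c-c_0)/p$. This gives (ii). In all other cases we obtain (i).

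Finally, let $f$ be a basic invariant in $S(V)$ or $S(V^*)$. A fixed power of $\operatorname{ad}f$ kills the generators of $\mathcal B$. For $p$ large, so does $\operatorname{ad}(f^p)=(\operatorname{ad}f)^p$. Hence $\mathcal B$ is $Z_0$-central, and (a) is proved.

## 3. A second grading

### 3.1

From now on $p$ is large and $c$ is as in 0.2. Let $S=\mathbf k[x_i^p,y_i^p]$ be the centre of the Weyl algebra, and let $B=S\rtimes W$. We give $x_i^p$ the bidegree $(1,1)$ and $y_i^p$ the bidegree $(-1,1)$. The two components are called the $z$-degree and the $v$-degree. We write $z^jv^lM$ for $M$ with its bidegrees raised by $(j,l)$. Let $M(E)=(S/(y_i^p))\otimes E$.

The completed Weyl algebra is an Azumaya algebra over $\hat S$, with fibre $\operatorname{End}(\mathbf k[x]/(x_i^p))$. The projection onto the constants lifts to a $W$-invariant idempotent of degree $0$. This idempotent gives a graded Morita equivalence between $\hat H_0$ and $\hat B$, taking $\Delta_0(E,j)$ to $z^jM(E)$. Here the $z$-degree is the degree of 2.1 divided by $p$.

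Composing with the equivalences of 2.5(a) for $0,2,\dots,c-2$, we identify $D^b(\hat H_c\text{-mod})$ with $D^b(\hat B\text{-mod})$. In particular the centre of $\hat H_c$ is identified with the local ring $Z=\hat S^W$, compatibly with the $z$-grading.

We identify the corresponding $z$-graded derived categories in the same way, and denote them by $\mathcal D$. Let $\tilde{\mathcal D}$ be the bounded derived category of finitely generated bigraded $B$-modules. Completion gives a functor $\tilde{\mathcal D}\to\mathcal D$.

Let $X,X'$ lie in the subcategory of $\tilde{\mathcal D}$ generated by the shifts of the $M(E)$. Then $\operatorname{Hom}^\bullet_{\mathcal D}(X,X')=\bigoplus_l\operatorname{Hom}^\bullet_{\tilde{\mathcal D}}(v^lX,X')$ is finite dimensional. We set
$$\chi(X,X')=\sum_{i,j,l}(-1)^i\dim\operatorname{Hom}_{\tilde{\mathcal D}}(z^jv^lX,X'[i])\,z^jv^l.$$
The Koszul resolution of $M(F)$ gives

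(a) $\chi(M(F),M(E))=\mathsf G_{EF}$.

### 3.2

We show:

(a) *Each $\Delta_c(E,0)$ lifts to an object $\tilde\Delta_c(E)$ of the subcategory generated by the shifts of the $M(F)$. The lifts can be chosen so that $[\tilde\Delta_c(E)]=\sum_F\mathsf S_{EF}[M(F)]$ for some $\mathsf S\in\mathcal U'_\nu$.*

This is clear for $c=0$. Assume it for $c$. In case 2.5(i) we keep the same lifts for $c+2$.

In case 2.5(ii), let $\tilde{\mathcal T}_E$ be generated by the objects $z^jv^l\tilde\Delta_c(F)$ with $j=\tau d_{EF}>0$ and $l\in\mathbf Z$. By 2.1(b) they form an exceptional collection. Taking successive cones of evaluation maps, we obtain a morphism $\tilde\Delta_c(E)\to\tilde N$ with cone in $\tilde{\mathcal T}_E$ and with $\operatorname{Hom}^\bullet(\tilde{\mathcal T}_E,\tilde N)=0$.

These two properties persist in $\mathcal D$, where they characterize $N_E$. We may therefore take $\tilde\Delta_{c+2}(E)=\tilde N$. Since $\tau<(c+2)/p$, this multiplies $\mathsf S$ on the left by an element of $\mathcal U'_{(c+2)/p}$. This proves (a).

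### 3.3

By 3.1(a) and 3.2(a),

(a) $\chi(\tilde\Delta_c(F),\tilde\Delta_c(E))=(\mathsf{SGS}^\dagger)_{EF}$.

By 2.1(b) this matrix lies in $\mathcal U_\nu$. By 1.1(a) so does $\mathsf S^\dagger$, and hence so does $\mathsf{SG}$. Thus $\mathsf S$ is the matrix $\mathsf S^\nu$ of 1.2(a), and the matrix in (a) is $\mathsf R^0$.

### 3.4

Let $P_E$ be the projective cover of $L_c(E,0)$. We show:

(a) *$P_E$ lifts to an object $\tilde P_E$ of $\tilde{\mathcal D}$.*

Let $g$ be the automorphism of $\hat B$ acting by $\xi^l$ in $v$-degree $l$. By 3.2(a), $g^*$ fixes every graded Verma module of $H_c$ up to isomorphism.

A complex $X$ with finite dimensional cohomology lies in $D^{\geq0}(\hat H_c)$ exactly when $\operatorname{Hom}(\Delta,X[i])=0$ for all $i<0$ and all graded Verma modules $\Delta$. Hence $g^*$ preserves the category of finite dimensional graded $\hat H_c$-modules. It fixes each simple object, since that is the unique simple quotient of a Verma module. The spaces $\operatorname{Hom}^\bullet(P_E,L)$, for $L$ simple, characterize $P_E$ among perfect complexes. Therefore $g^*P_E\cong P_E$.

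Represent $P_E$ by a minimal complex of graded projective $\hat B$-modules. The isomorphism just found gives a $g$-semilinear automorphism of this complex. Since $\xi$ has infinite order, each eigenvalue occurs in only finitely many layers of the radical filtration. The sum of the generalized eigenspaces is thus a complex of finitely generated projective $B$-modules whose completion is $P_E$. As $P_E$ is indecomposable, the eigenvalues lie in one coset of $\xi^{\mathbf Z}$. They provide the $v$-grading, and (a) follows.

### 3.5

Let $A$ be the bigraded endomorphism algebra of $\bigoplus_E\tilde P_E$, with the opposite multiplication, and let $1_E$ be its idempotents. It is finite over $S^W$. Its completion $\hat A$ is the basic algebra of $\hat H_c$. Since $\bigoplus_E\tilde P_E$ is a tilting complex, $\tilde{\mathcal D}$ is also the derived category of bigraded $A$-modules. We remain free to multiply each $\tilde P_E$ by a power of $v$.

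## 4. Double affine Hecke algebras and local systems

### 4.1

Let $\mathfrak B$ be the double affine braid group attached to the lattices $\Lambda,\Lambda^*$. It is generated by $T_0,\dots,T_r$, by the $X^\beta$ $(\beta\in\Lambda^*)$, and by a central element $\mathbf q$. The algebra $\mathbb H$ is the quotient of $\mathbf C[\mathfrak B]$ by
$$\mathbf q=q,\qquad (T_i-t^{1/2})(T_i+t^{-1/2})=0.\tag{a}$$
We take $t^{1/2}$ to be a power of $q$.

A rational $W$-invariant inner product makes $\mathcal E=(\mathbf Y/\Lambda)\times(\mathbf Y^*/\Lambda^*)$ an abelian variety with an action of $W$. Let $\mathcal E^\circ$ be the complement of the divisors
$$\{(y,x):\ \langle y,\alpha\rangle\in\mathbf Z,\ \langle\check\alpha,x\rangle\in\mathbf Z\},$$
where $\alpha$ runs over the roots. We use the description due to van der Lek and Cherednik, see [Le], [Ch, Chapter 3]:

(b) *$\mathfrak B/\langle\mathbf q\rangle$ is the orbifold fundamental group of $\mathcal E^\circ/W$. The meridians of the removed divisors are the conjugates of the $T_i$.*

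### 4.2

An *arc loop* is a small circle in a holomorphic disc in $\mathcal E$ whose punctured disc lies in $\mathcal E^\circ$. We show:

(a) *Any lift to $\mathfrak B$ of an arc loop has finite order on every finite dimensional $\mathbb H$-module $M$.*

Near the centre of the disc, $\mathcal E^\circ$ is the complement of the reflection arrangement of a reflection subgroup $W_1\subset W$. Lift the standard generators of the braid group of $W_1$ to conjugates $\sigma_j$ of the $T_i$.

Each braid relation holds up to a factor $\mathbf q^n$. It therefore says that some $\sigma_j$ is conjugate to some $\mathbf q^n\sigma_{j'}$. Comparing eigenvalues on $M\ne0$ gives $q^n\in\{1,-t,-t^{-1}\}$. Since $p$ is odd, $q^n=1$.

Thus the $\sigma_j$ make $M$ a module over the Iwahori–Hecke algebra of $W_1$ with parameter $t$. This algebra and its parabolic subalgebras are semisimple, because $p\nmid|W|$. The full twist of a parabolic subgroup acts by a scalar on each simple module of its own Hecke algebra. Taking determinants shows that the scalar is a root of unity. Hence every such full twist has finite order on $M$.

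Now lift the disc to the normal crossings model of the arrangement [DP]. The arc loop becomes a product of powers of commuting boundary meridians. Each of these is conjugate to the full twist of a parabolic subgroup. This proves (a).

### 4.3

Let $L_1,\dots,L_n$ be finite dimensional simple $\mathbb H$-modules, and let $\mathcal C$ be the category of their iterated extensions. We show:

(a) *There are a smooth projective variety and simple local systems $\mathcal L_1,\dots,\mathcal L_n$ on it whose category of iterated extensions is equivalent to $\mathcal C$.*

By Selberg's lemma, $\mathfrak B/\langle\mathbf q^p\rangle$ has a normal subgroup $\mathfrak B'$ of finite index which maps trivially to $W$ and has torsion-free image in $GL(\bigoplus_j L_j)$. Let $\Gamma$ be the finite quotient. The group $\mathfrak B'$ meets $\langle\mathbf q\rangle$ trivially. It is therefore the fundamental group of a finite étale cover $\mathcal Y^\circ$ of $\mathcal E^\circ$, on which $\Gamma$ acts.

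Choose a smooth projective $\Gamma$-equivariant compactification $\mathcal Y$ of $\mathcal Y^\circ$. The kernel $N$ of $\pi_1(\mathcal Y^\circ)\to\pi_1(\mathcal Y)$ is generated by the boundary meridians, which are arc loops. By 4.2(a) they have finite order on every $M\in\mathcal C$. By the choice of $\mathfrak B'$ they then act trivially on each $L_j$. So they act unipotently on $M$, hence trivially. Thus $\mathcal C$ consists of representations of
$$\pi=(\mathfrak B/\langle\mathbf q^p\rangle)/N.$$

Conversely, $\mathbf q$ has finite order in $\pi$. So does each $T_i$, because a power of it lifts to a punctured disc in $\mathcal Y^\circ$, and this extends to a disc in $\mathcal Y$. These elements are therefore semisimple on every finite dimensional representation of $\pi$. If the composition factors are among the $L_j$, the relations 4.1(a) follow, and the representation lies in $\mathcal C$.

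Finally, let $\mathcal Y'$ be a simply connected smooth projective variety on which $\Gamma$ acts freely [Se]. Then $(\mathcal Y\times\mathcal Y')/\Gamma$ is smooth and projective, with fundamental group $\pi$. This proves (a).

### 4.4

We use the following theorem of Simpson [Si, Lemma 2.2 and §3], which extends work of Goldman and Millson [GM]. If $\mathcal L$ is a semisimple local system on a smooth projective variety, the differential graded algebra of forms with values in $\operatorname{End}\mathcal L$ is formal. Consequently, iterated extensions of the summands of $\mathcal L$ are the finite dimensional nilpotent modules over a quadratic algebra. Its generators are dual to $H^1(\operatorname{End}\mathcal L)$, and its relations are dual to the cup product $H^1\otimes H^1\to H^2$.

Together with 4.3(a), this gives:

(a) *$\mathcal C$ is equivalent to the category of finite dimensional nilpotent modules over a quadratic algebra.*

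## 5. A periodic arrangement

### 5.1

In this section $c\neq0$, and we replace $c$ by its residue in $\{1,\dots,p-1\}$. Let $W_a=W\ltimes\Lambda$. Let $\gamma_0$ be the fundamental alcove, with simple affine roots $a_i$ and reflections $s_i$.

The trigonometric Cherednik algebra $H^{\mathrm{tr}}_c$ and the algebra $\mathbb H$ are the subalgebras of $\mathbf k(V)\rtimes W_a$ and $\mathbf C(X)\rtimes W_a$ generated by $\mathbf k[V]$, respectively $\mathbf C[\Lambda^*]$, together with the elements
$$\theta_i=\frac{a_i-c}{a_i}(s_i-1),\qquad\text{respectively}\qquad\theta_i=\frac{X^{a_i}-q^c}{X^{a_i}-1}(s_i-1).$$
Here $X^{\beta+n}=q^nX^\beta$ and $T_i=t^{1/2}(1+\theta_i)$; see [Ch].

An element $\lambda\in\Lambda/p\Lambda$ defines a point of $V$, and also a character $X^\beta\mapsto q^{\langle\lambda,\beta\rangle}$. We call these weights *integral*. The *character* of a module $M$ is the function $\lambda\mapsto\dim M_\lambda$, where $M_\lambda$ is the generalized weight space.

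### 5.2

We treat the two algebras together, over $K=\mathbf k$ or $K=\mathbf C$. The stabilizer of the weight $0$ is $W'=W\ltimes p\Lambda$. The completed local ring at this weight is $W$-equivariantly identified with the completed symmetric algebra $\hat O$ of $K\otimes\Lambda^*$. For $\mathbb H$ we use $X^\beta=e^\beta$. The group $W'$ acts on $\hat O$ through $W$.

The alcoves $\gamma=w^{-1}\gamma_0$ contained in $p\gamma_0$ are in bijection with the integral weights, by $\gamma\mapsto w(0)$. Complete the algebra at the integral weights. Conjugation by the elements $w$ embeds the completion in the algebra of matrices over $\operatorname{Frac}(\hat O)\rtimes W'$, indexed by these alcoves.

By a *$p$-root* we mean an affine root $a=\alpha+n$ with $p\mid n$; its *strip* is the set $|a|<c$. Let $b=a_i\circ w=\beta+n$. This affine root is positive on $\gamma$ and defines a wall of $\gamma$. Up to units of $\hat O$ and diagonal terms in $\hat O$, the element $\theta_i1_\gamma$ is as follows.

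(i) If $p\mid n$, so that $b=0$ is a wall of $p\gamma_0$, it is $\beta^{-1}(s_b-1)1_\gamma$.

(ii) If $n\equiv-c$, so that passing from $\gamma$ to $s_b\gamma$ enters a strip, it is $\beta$ times the matrix unit $\gamma\to s_b\gamma$.

(iii) In all other cases it is the matrix unit $\gamma\to s_b\gamma$.

Indeed, for $p\nmid n$ the off-diagonal entry is $(b+c)/b$, respectively $(X^{-b}-q^c)/(X^{-b}-1)$.

The boundaries of the strips cut $p\gamma_0$ into convex *regions*. By (iii), alcoves in the same region give isomorphic idempotents.

Let $O$ be the symmetric algebra of $\Lambda^*$ over $\mathbf Z[1/|W|]$, and let $\delta\in O$ be the product of the positive roots. Let $\mathfrak A$ be the ring of matrices over $O[\delta^{-1}]\rtimes W'$, indexed by the regions, generated by the following elements:

- the elements of $O1_\sigma$, for each region $\sigma$;
- the elements (i), for regions adjacent to a wall of $p\gamma_0$;
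- the elements (ii) and (iii), for pairs of adjacent regions.

After rescaling by $1/p$, the ring $\mathfrak A$ depends only on the combinatorial type of the arrangement of the hyperplanes $\{b=c/p\}$ in $\gamma_0$, where $b$ runs over the affine roots. Hence:

(a) *Only finitely many rings $\mathfrak A$ occur as $p$ and $c$ vary.*

### 5.3

Let $C=O^W\otimes\mathbf Z[p\Lambda]^W$, viewed as a ring of central scalar matrices. We show:

(a) *After inverting finitely many primes, $\mathfrak A$ contains $C$ and is a finite $C$-module.*

The ring $O[\delta^{-1}]\rtimes W'$ acts faithfully on the group ring $O[\delta^{-1}][p\Lambda]$. For a region $\sigma$, let $\Sigma(\sigma)$ be the set of $p$-roots whose strip contains $\sigma$. Set
$$M_\sigma=\{f\in O[p\Lambda]:\ s_af\equiv f\bmod\alpha\ \text{ for all }a=\alpha+n\in\Sigma(\sigma)\}.$$
This is an $O$-module containing $\delta O[p\Lambda]$, and it is finite over $C$. The generators (ii) and (iii) clearly preserve $\bigoplus_\sigma M_\sigma$.

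For the generators (i), let $\sigma$ be adjacent to the wall $a=0$ and let $f\in M_\sigma$. The set $\Sigma(\sigma)$ contains $a$ and is stable under $s_a$. Hence $s_af-f=\alpha f'$ lies in $M_\sigma$, where $f'\in O[p\Lambda]$ is $s_a$-invariant. Let $b\in\Sigma(\sigma)$ with $b\neq\pm a$. Since $c<p$, its linear part $\beta$ is different from $\pm\alpha$. We have
$$\alpha(s_b-1)f'\equiv(s_b-1)(\alpha f')\equiv0\pmod\beta.$$
Thus $f'\in M_\sigma$. It follows that $\mathfrak AC$ embeds in $\operatorname{End}_C(\bigoplus_\sigma M_\sigma)$, so it is finite over $C$.

It remains to prove that $\mathbf C[p\Lambda]^W\subset\mathbf C\otimes\mathfrak A$. Let $\mu\in p\Lambda$. The symmetric sum $\sum_{\mu'\in W\mu}Y^{\mu'}$ of Bernstein elements is central in $\mathbb H$. This follows by Cherednik's duality from the evident analogue for $X$.

The image of this sum is a scalar matrix preserving the completions of the $M_\sigma$. So it lies in $\hat O[p\Lambda]^W$. By the triangularity of the operators $Y^{\mu'}$, it is supported on the convex hull of $W\mu$. Its extreme coefficients are, up to a nonzero constant, products of factors $(X^b-q^c)/(X^b-1)$ over full periods $b,b+1,\dots,b+p-1$. Each full period contributes $1$.

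The ring $\mathfrak A$ is graded by polynomial degree, so the degree $0$ component of this element lies in $\mathbf C\otimes\mathfrak A$. That component is a nonzero multiple of the orbit sum of $\mu$, plus lower orbit sums. Induction on $\mu$ proves (a).

By (a) and generic freeness, $\mathbf k\otimes\mathfrak A$ embeds in its matrix algebra for $p$ large. From 5.2 we conclude, in both cases:

(b) *The category of finite dimensional modules with integral weights is equivalent to the category of finite dimensional $K\otimes\mathfrak A$-modules on which the augmentation ideal $O^W_+$ is nilpotent. The weight space attached to an alcove $\gamma\subset\sigma$ corresponds to the image of $1_\sigma$.*

### 5.4

We show:

(a) *The category of finite length $\hat H_c$-modules is equivalent to a block of the category of finite dimensional $H_c^{\mathrm{tr}}$-modules with integral weights. The equivalence preserves dimensions.*

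Let $T=\operatorname{Spec}\mathbf k[\Lambda]$. In their Dunkl realizations, $H_c$ completed along $0\in V$ and $H_c^{\mathrm{tr}}$ completed along $1\in T$ have the same intrinsic description, as in [Et]. Each is generated by functions, by $W$, and by the operators
$$\eta+c\sum_s\frac{\eta(f_s)}{f_s}(s-1).$$
Here $\eta$ is a vector field and $f_s$ is any equation of the fixed hypersurface of $s$. Since $p\nmid|W|$, the two formal neighbourhoods are $W$-equivariantly isomorphic. This identifies finite dimensional $H_c$-modules supported at $0$ with finite dimensional $H_c^{\mathrm{tr}}$-modules supported at $1$.

The finite length $\hat H_c$-modules form a single block of this category, because $Z$ is local. Their weights therefore lie in one $W_a$-orbit. The vector $1$ of the polynomial representation has weight $c\check\rho\in\Lambda/p\Lambda$, and its image in $L_c(\mathrm{triv})$ is nonzero. This proves (a).

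### 5.5

A *$\xi$-scaling* of a complete semilocal algebra is an automorphism which is the identity modulo $J$ and is multiplication by $\xi$ on $J/J^2$. Its existence is Morita invariant and passes to blocks.

For a point $x:C/(O^W_+)\to K$, let $\hat{\mathfrak A}_x$ be the completion of $K\otimes\mathfrak A$ at $x$. If $K=\mathbf C$, then by 5.3(b) and 4.4(a) it is Morita equivalent to a completed quadratic algebra. Hence it has a scaling by every nonzero scalar. We show:

(a) *For $p$ large and every point $x$ with values in $\overline{\mathbf F}_p\subset\mathbf k$, the algebra $\hat{\mathfrak A}_x$ has a $\xi$-scaling.*

Let $\mathcal Z\subset\operatorname{Spec}C/(O^W_+)$ be an irreducible closed subset whose generic point has characteristic $0$. Let $x$ be a complex point over the generic point. Choose $\xi_0\in\mathbf C$ transcendental over $x(C)$, and restrict a $\xi_0$-scaling to a homomorphism $\psi:\mathbf C\otimes\mathfrak A\to\hat{\mathfrak A}_x$.

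By 5.3(a), such homomorphisms are the solutions of a finite system of polynomial equations in the completed local ring of $\mathbf C\otimes C$ at $x$. By Artin approximation [Ar, Theorem 1.10], there is a solution $\psi'$ over an étale neighbourhood of $x$ with $\psi'\equiv\psi\bmod J^2$.

The neighbourhood, the map $\psi'$, the ideal $J$ with its split semisimple quotient, and the two congruences defining a scaling are all defined over a finitely generated subring of $\mathbf C$. The spectrum of this ring dominates $\mathcal Z\times\mathbf A^1$. By specialization we obtain the same data at $(x',\xi)$, for all $\overline{\mathbf F}_p$-points $x'$ in a dense open subset of $\mathcal Z$.

The specialized map preserves $J$, so it extends to an endomorphism of $\hat{\mathfrak A}_{x'}$. This endomorphism acts on $J^n/J^{n+1}$ by $\xi^n$, hence it is a $\xi$-scaling. By Noetherian induction, the remaining points lie over finitely many primes. In view of 5.2(a), this proves (a).

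Combining (a) with 5.3(b) and 5.4(a), we obtain:

(b) *The algebra $\hat A$ of 3.5 has a $\xi$-scaling.*

For $c=0$, statement (b) is obvious from 3.1.

## 6. Positivity

### 6.1

We show:

(a) *Every $Z$-linear automorphism $\theta$ of $\hat A$ has a power which is inner.*

The regular locus of $\operatorname{Spec}Z$ is the image of the locus where $W$ acts freely. Over it, $\hat B$ is Morita equivalent to $Z$. A tilting complex over a commutative local ring is a shifted free module, so $\hat A$ is Azumaya there. Moreover $\hat A$ is a reflexive $Z$-module, being free over $\hat Z_0$.

Hence $I_\theta=\{f\in\hat A: fa=\theta(a)f\text{ for all }a\}$ is a reflexive $Z$-module of rank one. On the regular locus it is locally generated by a unit. The map $\theta\mapsto[I_\theta]$ is a homomorphism to the class group of $Z$, which is killed by $|W|$. If $[I_\theta]=0$, a generator of $I_\theta$ is invertible in codimension one, hence invertible. This proves (a).

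### 6.2

Let $\phi$ be a $\xi$-scaling of $\hat A$. After composing with an inner automorphism defined by an element of $1+J$, we may assume that $\phi$ fixes each $1_E$. We shall freely replace $\phi$ and $\xi$ by their powers.

By purity of the branch locus, the free locus in $\operatorname{Spec}\hat S$ is the universal étale cover of the regular locus of $\operatorname{Spec}Z$. Hence every automorphism of $Z$ lifts to an automorphism of $\hat S$ normalizing $W$. We may assume that the lift of $\phi$ commutes with $W$.

Let $\mathfrak m$ be the maximal ideal of $\hat S$. The lift acts on $\mathfrak m/\mathfrak m^2\cong V\otimes\mathbf k^2$ through an element of $GL_2(\mathbf k)$. Let $a,b$ be its eigenvalues. We show:

(a) *After replacing $\phi$ by $\phi^2$, we have $a=b$ and $a^2=\xi^n$ for some $n\geq1$.*

The space $Q=(\mathfrak m^2/\mathfrak m^3)^W=S^2(\mathbf k^2)$ is a quotient of $Z\cap J$, and every automorphism of $Z$ acts on it. The eigenvalues of $\phi$ on $Q$ are $a^2,ab,b^2$. Let $Q_n$ be the image of $Z\cap J^n$ in $Q$. Then $\phi$ acts on $Q_n/Q_{n+1}$ by $\xi^n$.

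The filtration $(Q_n)$ can equally be defined using the radical of $\hat H_c$. It is therefore compatible with the $z$-grading, whose degrees on $Q$ are $2,0,-2$. It is also stable under the Fourier automorphism $x\mapsto y$, $y\mapsto-x$ of $\hat H_c$, which exchanges the lines of degrees $2$ and $-2$. So these two lines occur in the same layer. Hence two of $a^2,ab,b^2$ are equal, which gives $a=\pm b$. This proves (a).

### 6.3

We show:

(a) *After multiplying the $\tilde P_E$ by suitable powers of $v$, the space $J/J^2$ is concentrated in a single $v$-degree $\lambda\in\mathbf Z_{>0}$.*

Let $g$ be the automorphism of $\hat A$ acting by $a^l$ in $v$-degree $l$, and let $\theta=\phi g^{-1}$. By 6.2(a), $\theta$ is pro-unipotent on $Z$. The Jordan decompositions on the quotients $\hat A/J^n$ define the semisimple part of $\theta$. It is a $Z$-linear automorphism fixing the $1_E$.

By 6.1(a), some power of it, say the $N$-th, is conjugation by a unit commuting with the $1_E$. Let $\sum_Eu_E1_E$ be the image of this unit in $\hat A/J$. If $1_E(J/J^2)1_F$ is nonzero in $v$-degree $l$, then
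$$(\xi a^{-l})^N=u_E/u_F.$$
Choose a homomorphism $\omega:\mathbf k^*\to\mathbf Q$ with $\omega(a)=1$, and set $\lambda=\omega(\xi)=2/n>0$. We obtain

(b) $l=\lambda+\omega(u_F)/N-\omega(u_E)/N$.

We claim that $\lambda$ is an integer. On $B$ the two degrees have the same parity. Since the $\tilde P_E$ are indecomposable, we may normalize them so that the same holds on $A$. Suppose that $1_E(J/J^2)1_F$ is nonzero in $z$-degree $j$. By the duality of 2.1, $1_F(J/J^2)1_E$ is nonzero in $z$-degree $-j$. The two $v$-degrees then have the same parity, and by (b) their sum is $2\lambda$. This proves the claim.

The quiver of $\hat A$ is connected, so by (b) the numbers $\omega(u_E)/N$ differ by integers. Shifting the $\tilde P_E$ by these integers proves (a).

### 6.4

We normalize the $\tilde P_E$ as in 6.3(a). Then $A$ is generated in $v$-degrees $0$ and $\lambda$, and its degree $0$ part is $\bigoplus_E\mathbf k1_E$. Let $\tilde L(E)$ be the simple module in bidegree $(0,0)$ corresponding to $L_c(E,0)$. We show:

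(a) *We have $\lambda=1$, and $A$ is Koszul.*

Minimal resolutions show that $\operatorname{Ext}^i(\tilde L(E),\tilde L(F))$ lies in $v$-degrees $\leq-i\lambda$. Now $S$ has $2r$ generators of $v$-degree $1$, and $W$ acts on their span with determinant $1$. Serre duality for $B$ therefore pairs the degree $l$ part of this group with the degree $-l-2r$ part of $\operatorname{Ext}^{2r-i}(\tilde L(F),\tilde L(E))$.

Applying this to the identity of $\tilde L(E)$ gives $-2r\leq-2r\lambda$, so $\lambda=1$. For general $i$ it then gives $l\geq-i$, hence $l=-i$. This proves (a).

## 7. Proofs

### 7.1

We prove Theorems 0.3 and 0.5, together with the existence statements in 1.3.

The object $\tilde\Delta_c(E)$ is a bigraded $A$-module with simple head. Choose $s(E)\in\mathbf Z$ so that $\Delta^\natural(E)=v^{s(E)}\tilde\Delta_c(E)$ has head $\tilde L(E)$. By 3.3,
$$\mathsf R_{EF}:=\chi(\Delta^\natural(F),\Delta^\natural(E))=v^{s(E)-s(F)}\mathsf R^0_{EF}.$$

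Let $\mathsf D_{EF}$ be the bigraded multiplicity of $\tilde L(F)$ in $\Delta^\natural(E)$. By 6.4(a), the part of $v$-degree $l$ of $\Delta^\natural(E)$ is its $l$-th radical layer. Hence $\mathsf D\in\mathcal U_\nu$, and the coefficients of $\mathsf D-1$ lie in $v\mathbf N[v]$.

Set $\mathsf K_{EF}=\chi(\Delta^\natural(F),\tilde L(E))$. We show:

(a) $\mathsf R=\mathsf{DK}$ *and* $1=\overline{\mathsf D}\mathsf K$.

Fix $F$ and $j$. For $N$ large, $J^N\Delta_c(E,0)$ lies in degrees greater than $pj-c\kappa_F$. By 2.1(a) it has no Ext from $\Delta_c(F,j)$. Additivity of $\chi$ on a composition series of $\Delta^\natural(E)/J^N\Delta^\natural(E)$ gives the first equality.

Let $\nabla_N\subset\nabla_c(E,0)$ be the dual of $\Delta_c(E,0)/J^N\Delta_c(E,0)$. Inside the injective hull of $L_c(E,0)$ over $\hat A/J^N$, it is the largest submodule whose composition factors above the socle have greater lowest degree than $L_c(E,0)$. It is therefore a bigraded submodule, with socle $\tilde L(E)$. Its $l$-th socle layer lies in $v$-degree $-l$, and is dual to the $l$-th radical layer of $\Delta_c(E,0)$.

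Thus, as $N$ grows, the multiplicities in $\nabla_N$ tend to the row of $\overline{\mathsf D}$ indexed by $E$. For $N$ large, 2.1(a) and 2.1(c) show that the coefficient of $z^j$ in $\chi(\Delta^\natural(F),\nabla_N)$ is $1$ if $(F,j)=(E,0)$, and is $0$ otherwise. This gives the second equality.

From (a) we obtain $\mathsf R=\mathsf D\overline{\mathsf D}^{-1}$. Hence $\mathsf R\overline{\mathsf R}=1$ and $\mathsf D=\mathsf R\overline{\mathsf D}$. This proves existence in 1.3(a) and 1.3(b), and by uniqueness $\mathsf D=\mathsf D^\nu$.

Theorem 0.5 now follows from 6.4(a) and the definition of $\mathsf D$. Setting $v=1$ gives Theorem 0.3.

### 7.2

By 2.1(a), the entries of $\mathsf D^{-1}=\overline{\mathsf K}$ are Laurent polynomials. Let $m_{E,F,j}\in\mathbf Z$ be their coefficients at $v=1$. Inverting the formula of Theorem 0.3 and letting $u\to1$, we obtain
$$\dim L_c(E)=\frac{(-1)^r}{r!}\sum_{F,j}m_{E,F,j}\,\dim F\,(pj-cd_{EF})^r.$$
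In particular, as long as $c/p$ stays between two consecutive fractions $j/d_{EF}$, the dimension of $L_c(E)$ is a homogeneous polynomial of degree $r$ in $p$ and $c$.

### 7.3

We prove Theorem 0.6. Part (a) is 4.4(a).

For (b), attach to each geometric point of $\operatorname{Spec}C/(O^W_+)$ the set of dimension vectors $(\dim1_\sigma L)_\sigma$ of the simple $\mathfrak A$-modules $L$ over it. Since $\mathfrak A$ is finite over $C$, this is a constructible function. Hence, for $p$ large, a dimension vector occurs in characteristic $p$ exactly when it occurs in characteristic $0$. By 5.2(a) and 5.3(b), this proves the first assertion. The second follows from 5.4(a). $\square$
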